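# Maximum Matching in Multi-Pass Turnstile Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the trade-off between space, passes and approximation ratio for maximum matching in streams of edge insertions and deletions. Let $F_1=F_2=1, F_3=2,\dots$ be the Fibonacci numbers. For every number of passes $p$ and every $\alpha$ between a large enough constant and $n^{1/F_{p+3}}$, the space needed for an $\alpha$-approximation is
$$\tilde\Theta\Big(n\cdot\big(n/\alpha^{F_{p+3}}\big)^{1/(F_{p+2}-1)}\Big).$$
Previously, only the case $p=1$ was known. In particular, the best ratios achievable in near-linear space with $1,2,3,4,\dots$ passes are $n^{1/3},n^{1/5},n^{1/8},n^{1/13},\dots$, up to logarithmic factors.

The lower bound applies to arbitrary algorithms and, for fixed $p$, uses multigraph streams of polynomial length. For fixed $p$ and $\alpha=n^{o(1)}$, we obtain the optimal exponent even when each edge is inserted at most once.

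## 1 Introduction

A streaming algorithm for a large graph can save memory in two ways: it can settle for a worse solution, or it can read its input again. For maximum matching in graphs whose edges may be deleted, the first exchange rate has been known for a decade. We determine both.

**Dynamic Graph Streams.** Ahn, Guha and McGregor [AGM12] introduced graph streams with deletions. Konrad [Kon15] showed that deletions make matching hard: the one-pass space complexity of an $\alpha$-approximation lies between $\Omega(n^{3/2}/\alpha^4)$ and $\tilde O(n^2/\alpha^2)$. Independently, Assadi, Khanna, Li and Yaroslavtsev [AKLY16] found the correct order $n^2/\alpha^3$; see also [C+16]. The remaining lower-order factors were removed in [DK20, AS22].

With $p$ passes, a $2$-approximation can be found in space $\tilde O(n^{1+1/p})$ [LMSV11, AGM12]. The work closest to ours is by Assadi, Behnezhad, Konrad, Naidu and Sundaresan [ABKNS25], who proved that a constant approximation in space $\tilde O(n)$ takes $\Theta(\log\log n)$ passes. This fixes the number of passes up to a constant factor. To our knowledge, the optimal space exponent was not known for any $p\ge2$.

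**Summary of Our Results.** Put
$$g_p=F_{p+2}-1,\qquad S_p(n,\alpha)=n\cdot\big(n/\alpha^{F_{p+3}}\big)^{1/g_p}.$$
Let $\alpha\le n^{1/F_{p+3}}$, which is the whole range in which $S_p\ge n$. We prove that space $\Omega(S_p/p^5)$ is necessary (**Theorem 1**). We also prove that space $\tilde O(S_p)$ suffices, even on general graphs, once $\alpha$ exceeds an absolute constant (**Theorem 3**).

| Passes | Space for ratio $\alpha$ | Best ratio in space $\tilde O(n)$ |
|---|---|---|
| 1 (known) | $n^2/\alpha^3$ | $n^{1/3}$ |
| 2 | $n^{3/2}/\alpha^{5/2}$ | $n^{1/5}$ |
| 3 | $n^{5/4}/\alpha^{2}$ | $n^{1/8}$ |
| 4 | $n^{8/7}/\alpha^{13/7}$ | $n^{1/13}$ |
| 5 | $n^{13/12}/\alpha^{7/4}$ | $n^{1/21}$ |

This determines the semi-streaming pass complexity of constant approximation up to an *additive* constant (**Corollary 1**).

Theorem 1 concerns the multigraph model of [AGM12, AKLY16], with stream length and multiplicities $n^{O(p)}$. Restricting multiplicities to $\{0,1\}$ can make streaming problems easier [KP20], so we treat that model separately. There we prove a lower bound of $n^{1+1/g_p}/(\alpha\log n)^{O_p(1)}$ (**Theorem 2**). This is tight up to logarithmic factors for fixed $p$ and large constant $\alpha$. We do not determine the dependence on $\alpha$ in the restricted model.

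**Lower Bound via Communication Complexity.** We hide a random matching under $p$ levels of random stars. The stars of level $k$ have $D_k$ edges, and all star centers together form a small set.

Suppose that the space is $tn/\alpha$. We show that a pass made while level $k$ is still unknown reveals no more than querying roughly a $t/D_k$ fraction of the adjacency matrix. Such queries can test a $tD_{k-1}/D_k$ fraction of the vertices for being centers of level $k-1$. The next pass may read those vertices' entire neighborhoods. This is harmless as long as a typical star of level $k-2$ avoids them. Hence we need
$$D_k=t\,D_{k-1}D_{k-2},$$
which is the source of the Fibonacci numbers.

To turn passes into queries, we split the input into many additive shares, as Hosseini, Lovett and Yaroslavtsev [HLY19] did for one pass and modular updates. Our argument works over the integers and loses no passes. We bound the number of queries using an ordering of rows and columns in the spirit of Dark and Konrad [DK20].

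Theorem 2 adapts the hierarchical instances of [AKNS24, ABKNS25]. Its analysis uses the high entropy of the label that selects the relevant sub-instances, so that the algorithm can be allowed to learn many bits about each of them.

**Upper Bound.** We simulate a fractional peeling process (compare [KMNT20]) on nested vertex samples. Simulation on samples appears in [ACGMW15, C+18, ABKNS25], and our first pass uses vertex grouping as in [AKLY16, C+16]. The new step is to store the edges between an already processed sample and a *larger*, unprocessed one. One pass then both enlarges the sample and advances the process, and the sample sizes obey the recurrence above.

**Further Related Work.** Reductions from turnstile algorithms to linear sketches are given in [LNW14, AHLW16] for very long streams and in [JLY26] for polynomial-length streams. We do not invoke them. For insertion-only streams, the greedy algorithm was recently shown to be optimal among one-pass semi-streaming algorithms [AJX26].

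**Outline.** Section 2 fixes the model. Sections 3 and 4 prove the main lower bound, Section 5 treats simple streams, and Section 6 gives the algorithm. Two lemmas are proved in the appendix.

## 2 Preliminaries

Throughout, $n$ is sufficiently large, $p\le\log n$, and $F_0=0$. The notation $\tilde O$ hides a fixed power of $\log n$, and $\mathrm{TV}$ denotes total variation distance.

**Turnstile streams.** A stream is a sequence of unit insertions and deletions in which no edge multiplicity ever becomes negative. Its graph consists of the edges of positive final multiplicity. The stream is *simple* if all multiplicities stay in $\{0,1\}$.

Let $\mu$ be the size of a maximum matching. An $\alpha$-approximation algorithm outputs, after its last pass and with probability at least $2/3$, a matching of the graph of size at least $\mu/\alpha$. Our lower bounds allow free random bits and use bipartite graphs with $n$ vertices per side. Our algorithm handles streams of length up to $n^{O(\log n)}$.

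**Sketches.** Fix a set of vertex pairs before a pass. In space $\tilde O(1)$ and with error $1/\mathrm{poly}(n)$, one can estimate the number of edges in the set within a constant factor close to $1$ [KNW10]. With the same space and error, an *$\ell_0$-sampler* returns a uniformly random edge of the set or reports that there is none [JST11]. As in [Kon15], $O(z\log n)$ samplers *collect $z$ edges*: they return $z$ distinct edges, or all edges if there are fewer.

## 3 Hard Input Distribution

We identify potential edges with the *entries* $\mathcal E=[n]\times[n]$ and put $m=n^2$. A *line* is a row or a column.

**3.1. Hard Input Distribution: Global View.** Let $1\le\alpha\le n^{1/3}$, and let $r$ be a positive integer to be chosen later. Set
$$\gamma=\frac{10^{-4}}p,\qquad N=\Big\lfloor\frac n{40p\alpha}\Big\rfloor,\qquad t=\Big\lceil\frac{2000\,r}{\gamma^2N}\Big\rceil+1,$$
$$D_{-1}=1,\qquad D_0=\lceil\alpha\rceil,\qquad D_k=tD_{k-1}D_{k-2}=t^{g_k}D_0^{F_{k+1}}.$$
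We assume $D_p\le N$ until the proof of Theorem 1.

A *row star* of size $D$ consists of a uniformly random row, its *center*, and $D$ independent uniform entries of that row. Column stars are defined symmetrically. All of the following choices are independent.

1. Level $k\in[p]$ consists of $N$ row stars and $N$ column stars of size $D_k$.
2. Level $0$ consists of $n$ uniform entries, which we regard as stars of size $1$.
3. Each drawn entry of level $k$ receives a uniform weight in $[Q_k]$, where $Q_k=m^{4k}$.

The multiplicity vector $x\in\mathbb Z^{\mathcal E}$ is the sum of all weighted entries. At most $m$ entries are drawn in total.

With probability $1-o(1)$ we have $\mu\ge n/4$. Indeed, match level $0$ greedily. Until size $n/4$ is reached, each entry is accepted with probability at least $9/16$, and a Chernoff bound applies.

**3.2. Hard Input Distribution: Query View.** Let $\mathrm{cl}$ be a monotone map on subsets of $\mathcal E$ with $W\subseteq\mathrm{cl}(W)$ for all $W$. A term of a sequence of entries is *novel* if it does not lie in $\mathrm{cl}$ of the set of its predecessors. We call $\mathrm{cl}$ an *$r$-closure* if every sequence has at most $r$ novel terms. Linear span in an $r$-dimensional sketch is the guiding example. We do not assume idempotence, and we write $\mathrm{cl}^2=\mathrm{cl}\circ\mathrm{cl}$.

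Consider the following game. Initially all stars are hidden and $Z=\emptyset$. The rounds are numbered $k=p,\dots,1$. In round $k$:

1. The player chooses an $r$-closure.
2. Let $W$ be the set of entries of the hidden stars of level $k$. All entries outside $\mathrm{cl}^2(W)$ are added to $Z$.
3. The hidden stars of level $k$, and all hidden stars that meet $Z$, are revealed with their weights.

The player wins if it then outputs an $\alpha$-approximate matching. By induction on the rounds, given the player's view, the hidden stars are independent, and each has its original distribution conditioned on avoiding $Z$.

**Lemma 1.** *Fix an $r$-closure, an integer $D\le N$, and $Z\subseteq\mathcal E$ with $|Z|\le m/(2D)$. Call a line light if it has at most $n/(2D)$ entries in $Z$. Let $W$ be the set of entries of at least $N/2$ row stars and at least $N/2$ column stars of size $D$, all independent and conditioned on avoiding $Z$. Then the expected number of entries outside $Z\cup\mathrm{cl}^2(W)$ whose row and column are both light is at most $48mr/(ND)$.*

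*Proof.* Keep $h=\lceil N/2\rceil$ stars of each kind, with row centers $a_1,\dots,a_h$ and column centers $b_1,\dots,b_h$. Let $L_i$ be the set of entries of the first $i$ row stars, and $R_j$ that of the first $j$ column stars.

An unconditioned star avoids $Z$ with probability at least $1/2$, and the same holds given any light center. Hence a conditioned center takes each value with probability at most $2/n$, and each light value with probability at least $1/(2n)$. Given the center, the entries are independent and uniform on its line minus $Z$.

Let $\eta_i$ be the probability that one further such entry of row $a_i$ lies outside $\mathrm{cl}(L_i)$. List the entries of the row stars in order. Each of the $D$ entries of star $i$ is novel with probability at least $\eta_i$, so $\sum_i\eta_i\le r/D$. Since $b_j$ is independent of the row stars,
$$\Pr[(a_i,b_j)\notin Z\cup\mathrm{cl}(L_i)]\le2\eta_i.$$
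The same argument applies to columns. Call $(i,j)$ *good* if $(a_i,b_j)\in\mathrm{cl}(L_i)\cap\mathrm{cl}(R_j)$. In expectation, at most $4hr/D$ pairs are not good and have their entry outside $Z$.

Now list the entries of the good pairs in lexicographic order of $(i,j)$. The predecessors of $(i,j)$ lie in $\mathrm{cl}(L_{i-1})\cup\mathrm{cl}(R_{j-1})$, and at most $r$ terms are novel. Therefore
$$\sum_{i,j}\Pr\big[(a_i,b_j)\notin Z\cup\mathrm{cl}^2(L_{i-1}\cup R_{j-1})\big]\le 4hr/D+r.$$
The entry $(a_i,b_j)$ is independent of $L_{i-1}\cup R_{j-1}\subseteq W$. So each summand is at least $1/(4m)$ times the expectation in the statement. That expectation is thus at most $4m\big(4r/(hD)+r/h^2\big)\le48mr/(ND)$. ∎

**Lemma 2.** *Every player wins with probability at most $1/5$.*

*Proof.* Call $Z$ *$k$-small* if it is covered by at most $\gamma n/D_k$ lines together with a set $Z^\circ$ of at most $\gamma m/(16D_kD_{k-1})$ entries. In that case $|Z|\le2\gamma m/D_k$. We stop the game in round $k$ if one of the following happens:

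- at the start of the round, fewer than $N/2$ row stars or fewer than $N/2$ column stars of level $k$ are hidden;
- after step 2, the set $Z$ is not $(k-1)$-small.

Suppose that round $k$ reaches step 2, so that the old $Z$ is $k$-small. Apply Lemma 1 with $D=D_k$. A line that is neither light nor in the cover has more than $n/(4D_k)$ entries in $Z^\circ$. There are at most $\gamma n/(2D_{k-1})$ such lines, and we add them to the cover. By Markov's inequality, with probability at least $1-\gamma$ the number of new entries left uncovered is at most
$$\frac{48mr}{\gamma ND_k}\le\frac{\gamma m}{32D_{k-1}D_{k-2}}.$$
We add these to $Z^\circ$. Since $D_k\ge2D_{k-1}$ and $D_k\ge 2D_{k-2}$, the new $Z$ is $(k-1)$-small.

Next consider a hidden star of level $j<k$ and size $s$. Its conditional probability of being revealed in round $k$ of the stopped game is at most $4\gamma s/D_{k-1}$. Summing over $k>j$ gives at most $8\gamma s/D_j$. This is $8\gamma$ for $j\ge1$ and at most $8\gamma/\alpha$ for $j=0$. By Markov's inequality, the first stopping condition has probability at most $32\gamma$ per round. The game is therefore stopped with probability at most $33\gamma p$.

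If it is not stopped, each hidden entry of level $0$ is uniform on at least $m/2$ entries. It belongs to the output with probability at most $2/n$. So the expected number of level-$0$ entries output in unstopped games is at most $8\gamma n/\alpha+2$. A matching uses at most one entry from each of the other $2pN$ stars. Hence, except with probability $0.1+33\gamma p$, the output has at most
$$2pN+80\gamma n/\alpha+20<n/(4\alpha)$$
edges of the graph. Since $\mu\ge n/4$ with probability $1-o(1)$, the lemma follows. ∎

## 4 Multi-Pass Lower Bound

We now convert a deterministic $p$-pass algorithm with $S\le n^2$ bits of memory into a player. Set
$$\Lambda=(m^2+1)^p,\quad M=(m+1)mQ_p,\quad R=n^7\Lambda,\quad K=M^2n^8,\quad \ell=n^3,$$
$$J=p(K\ell+1),\qquad\sigma=2pS+\log(Jn),\qquad r=\lceil\sigma\rceil+3.$$

*The stream.* There are $J$ parties, forming $p$ consecutive groups of size $K\ell+1$, and one last party. Party $j\le J$ inserts an independent uniform vector $X_j\in\{0,\dots,R-1\}^{\mathcal E}$. The last party applies the update $x-\sum_jX_j$, changing each coordinate monotonically. The stream has length $n^{O(p)}$ and no multiplicity becomes negative.

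In each pass the parties forward the memory state in turn. We extend the algorithm's transitions arbitrarily to illegal streams, so that this protocol is defined for every $x\in\mathbb Z^{\mathcal E}$.

For $k\in[p]$, let $\Pi_k$ be the transcript up to the moment when group $k$ finishes in pass $p+1-k$. Let $\Pi_0$ be the full transcript. Then $\Pi_p$ does not depend on $x$, and *group $k$ is silent between $\Pi_k$ and $\Pi_{k-1}$*. Let $\mathrm{next}(\pi,x)$ be the law of $\Pi_{k-1}$ given $\Pi_k=\pi$ on input $x$. If $\pi$ has probability zero on $x$, it is an arbitrary law on extensions of $\pi$.

The shares of the silent group blur the input, in the following sense. Write $MV$ for the set of sums of $M$ elements of $V$. The proof is in Appendix A.1.

**Lemma 3.** *Let $U$ be a sum of $K\ell+1$ independent vectors, each uniform on a subset of $\{0,\dots,R-1\}^{\mathcal E}$ of density at least $2^{-\sigma}$. There is a set $V\subseteq\mathbb Z^{\mathcal E}$ with the following properties.*

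*(a) $0\in V=-V$, and any $r$ integer vectors of $\ell_\infty$-norm at most $\Lambda$ have a combination in $V$ with coefficients in $\{0,\pm1\}$, not all zero.*

*(b) For all $v\in MV$ and $f:\mathbb Z^{\mathcal E}\to[0,1]$, we have $|\mathbb Ef(U+v)-\mathbb Ef(U)|\le\frac2n\mathbb Ef(U)+e^{-n^5}$.*

**Lemma 4.** *For each $k\in[p]$, one can assign to every value $\pi$ of $\Pi_k$ a set $V(\pi)$ satisfying (a) so that, on every input $x$,*
$$\mathbb E\sup_{v\in MV(\Pi_k)}\mathrm{TV}\big(\mathrm{next}(\Pi_k,x),\mathrm{next}(\Pi_k,x+v)\big)\le4/n.$$

*Proof.* Let $A_j(\pi)$ be the set of values of $X_j$ consistent with $\pi$. It is determined by at most $2p$ memory states. Since $X_j$ is uniform and lies in $A_j(\Pi_k)$, the probability that some $A_j(\Pi_k)$ has density below $2^{-\sigma}$ is at most $J2^{2pS-\sigma}=1/n$. For such $\pi$ put $V(\pi)=\mathbb Z^{\mathcal E}$. For all other $\pi$, apply Lemma 3 to the sets $A_j(\pi)$ of group $k$.

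Let $\pi'$ be a value of $\Pi_{k-1}$ extending a $\pi$ of the second kind. Let $\omega(\pi')$ be the product of the densities of $A_1(\pi'),\dots,A_J(\pi')$. Group $k$ has the same sets under $\pi'$ as under $\pi$. So the probability of $\pi'$ on input $x$ is
$$P_x(\pi')=\omega(\pi')\,\mathbb Ef_{\pi'}(U-x).$$
Here $f_{\pi'}(u)$ is the probability that $-u-\sum_{j\notin\text{group }k}X_j$ is an input of the last party consistent with $\pi'$, when each $X_j$ is uniform on $A_j(\pi')$. By (b), for $v\in MV(\pi)$,
$$\sum_{\pi'\text{ extending }\pi}|P_{x+v}(\pi')-P_x(\pi')|\le\frac2nP_x(\pi)+e^{-n^5}\sum_{\pi'\text{ extending }\pi}\omega(\pi').$$
The distance in the statement is at most the left side divided by $P_x(\pi)$.

Once the at most $p$ messages of the last party are fixed, distinct transcripts have disjoint sets $\prod_jA_j$. Hence the sum of $\omega(\pi')$ over all $\pi'$ is at most $2^{pS}$. The expectation is thus at most $1/n+2/n+2^{pS}e^{-n^5}\le4/n$. ∎

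**Lemma 5.** *If the algorithm succeeds on this stream with probability $\theta$, then some player wins the game with probability at least $\theta-5p/n$.*

*Proof.* *The closure.* Let $V$ satisfy (a), and let $\Psi$ be an integer linear map with $\|\Psi\mathbf 1_e\|_1\le\Lambda$ for all entries $e$. Define
$$e\in\mathrm{cl}(W)\iff\Psi(\mathbf 1_e-c)\in V\text{ for some }c\in\{0,\pm1\}^{\mathcal E}\text{ supported on }W.$$
This is an $r$-closure. Indeed, suppose a sequence had $r$ novel terms, and apply (a) to their vectors $\Psi\mathbf 1_e$. The last term with a nonzero coefficient would not be novel.

Applying the definition twice, each $e\in\mathrm{cl}^2(W)$ has an integer vector $C\mathbf 1_e$ supported on $W$ with
$$\|C\mathbf 1_e\|_1\le m^2,\qquad\Psi(\mathbf 1_e-C\mathbf 1_e)\in(m+1)V.\tag{1}$$
Choose these vectors by a fixed rule, and put $C\mathbf 1_e=0$ for all other $e$. This defines a linear map $C$.

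*The player.* It maintains a transcript $\pi$, a vector $z$ and a map $\Psi$. Initially $\pi$ is a sample of $\Pi_p$, $z=0$ and $\Psi=I$. In round $k$ it plays the closure defined by $V(\pi)$ and $\Psi$. Let $y_k$ and $y_{\rm low}$ be the weight vectors of the stars revealed in this round, of level $k$ and of lower levels respectively. The player performs, in order,
$$z\leftarrow z+\Psi(y_k+y_{\rm low}),\qquad\Psi\leftarrow\Psi(I-C),\qquad\pi\leftarrow\text{a sample of }\mathrm{next}(\pi,z).$$
The $\ell_1$ operator norm of $\Psi$ grows by a factor of at most $m^2+1$ per round, so it stays at most $\Lambda$. At the end, the player returns the output determined by $\pi$.

*The real process.* Let $y'$ be the weight vector of the stars still hidden after round $k$. Run the same procedure with two changes: use the true transcript on input $x$, and replace $y_k$ by $y_k+Cy'$ in the update of $z$. By induction, $x=z+\Psi y'$ after each round.

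The vector $y'$ is supported on $\mathrm{cl}^2(W)$, and $\|y'\|_1\le mQ_{k-1}$. By (1), after the update of round $k$,
$$x-z\in MV(\Pi_k),\qquad\|Cy'\|_1\le Q_k/m.\tag{2}$$

*Comparison.* Let the *state* consist of the positions of all stars, the set of hidden stars with their weights, and $(Z,\pi,z,\Psi)$. Initially it has the same law in both processes. We show that each round increases the distance between the two laws by at most $5/n$.

First, in the real round, replace $\mathrm{next}(\pi,x)$ by $\mathrm{next}(\pi,z)$. By (2) and Lemma 4, this costs at most $4/n$.

The modified round is a randomized function of the state. We may therefore apply it to the game's state instead, at the cost of the distance accumulated so far.

In the game, the hidden weights are uniform and independent of the rest of the state. Condition on the entire state except the hidden weights of level $k$. Then $Cy'$ is a fixed vector supported on $W$, and adding it to $y_k$ amounts to shifting independent uniform variables on $[Q_k]$. By (2), omitting the shift costs at most $1/m$. What remains is the player's round.

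Success depends only on the positions and the final transcript, so the lemma follows. ∎

**Theorem 1.** *Let $1\le p\le\log n$ and $1\le\alpha\le n^{1/F_{p+3}}$. Every randomized $p$-pass $\alpha$-approximation algorithm for bipartite matching in turnstile streams of length $n^{O(p)}$ uses $\Omega(S_p(n,\alpha)/p^5)$ bits.*

*Proof.* Let $S$ be the space used. We may assume $S\le n^2$. A uniformly random perfect matching contains $j$ given edges with probability at most $(e/n)^j$. With its coins fixed, the algorithm has at most $2^S$ outputs. Hence $S=\Omega((n/\alpha)\log n)$. It follows that $r=O(pS)$ and $t=O(p^4S\alpha/n)$.

Suppose that $D_p\le N$. Fix the coins so that the algorithm succeeds on our distribution with probability at least $2/3$. Then Lemma 5 contradicts Lemma 2.

So $D_p>N$. Using $F_{p+1}\le g_p$ and $g_p+F_{p+1}+1=F_{p+3}$, we get
$$t>\Big(\frac N{(2\alpha)^{F_{p+1}}}\Big)^{1/g_p}=\Omega\Big(\frac{\alpha\,S_p(n,\alpha)}{pn}\Big).$$
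Comparing the two bounds on $t$ gives the result. ∎

## 5 Lower Bound for Simple Streams

In this section $p$ is fixed and the parameters are chosen afresh. Let $\epsilon=4^{-p}/(24p\alpha)$. By padding with isolated vertices, assume that $n=t^{g_p}$ for an integer $t$. Assume also that $\epsilon t\ge4$, since Theorem 2 below is trivial otherwise. Set
$$n_{-1}=n_0=1,\quad q_k=tn_{k-2},\quad n_k=q_kn_{k-1}=t^{g_k},\quad h_k=\lceil\epsilon q_k\rceil,\quad\nu_k=n/n_k.$$

*Instances.* A *label* of a $q\times q$ grid, with parameter $h\le q$, is a list of rows $a_1,\dots,a_h$, columns $b_1,\dots,b_h$ and cells $c_1,\dots,c_q$, with repetitions allowed. Cells in a listed row or column are *noise*. The other listed cells are *special*. All remaining cells are *discarded*.

An instance of level $0$ is one potential edge, whose label is a fair bit that says whether the edge is present. An instance of level $k\ge1$ is a $q_k\times q_k$ grid of independent instances of level $k-1$, its *children*, with an independent uniform label of parameter $h_k$. Its graph is the $n_k\times n_k$ block matrix of its children's graphs, with the discarded blocks set to zero.

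The input is an instance of level $p$. We call it *active*, and special children of active instances are also active. There are at most $\nu_k$ active instances of level $k$.

The greedy argument of Section 3.1 shows that, with probability $1-o(1)$, every instance of every level $k\ge1$ has at least $q_k/4$ special children in distinct rows and columns. Hence $\mu\ge4^{-p}n/3$ with probability $1-o(1)$.

Every non-active edge of the final graph lies in a listed row or column of an active instance. These edges are therefore covered by $\sum_k2h_k\nu_kn_{k-1}\le4p\epsilon n$ vertices. So with probability $1-o(1)$, every correct output contains at least $\epsilon n$ active edges.

*The stream.* Party $0$ inserts all edges whose bit is $1$. For $k=1,\dots,p$, party $k$ deletes the graphs of the discarded children of all instances of level $k$. Its input consists of all labels of level $k$ and the full contents of those discarded children. Each edge is inserted at most once and deleted at most once.

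The next lemma plays the role of Lemma 1. It permits correlation between labels and contents, which arises because a party knows what it deletes. The proof is in Appendix A.2.

**Lemma 6.** *Consider $\nu\ge1$ grids of size $q\times q$. Let $Y$ assign to each cell a symbol from an alphabet of size $2^\beta\ge2$, and let $P$ assign to each grid a label with parameter $h$. Their joint law is arbitrary. Let $\mathcal P$ be the set of all label assignments, and put*
$$\Delta=\nu q^2\beta-H(Y\mid P),\qquad\kappa=\log|\mathcal P|-H(P\mid Y).$$
*If $\mathrm{Sp}$ and $\mathrm{Di}$ denote the special and discarded cells, then*
$$\beta\,\mathbb E|\mathrm{Sp}|-H(Y_{\rm Sp}\mid Y_{\rm Di},P)\le\frac{2q\Delta}{h^2}+\kappa+O\Big(\nu q\beta\Big(\frac\kappa{\nu h}\Big)^{1/4}\Big).$$

**Theorem 2.** *For fixed $p$ and every $\alpha\ge1$, every randomized $p$-pass $\alpha$-approximation algorithm for bipartite matching in simple streams uses at least $n^{1+1/g_p}/(\alpha\log n)^{O_p(1)}$ bits.*

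*Proof.* Fix the coins so that the success probability on our distribution is at least $2/3$, and let $S$ be the space. For $0\le k\le p$ define:

- $P_k$: the labels of the active instances of level $k$.
- $\Phi_k$: all labels except those of the non-discarded children of active instances of level $k+1$. For $k=p$, only the root label is omitted.
- $\Pi_k$: the transcript through the message of party $k$ in pass $p-k$. Thus $\Pi_p$ is empty.

Put $I_k=I(P_k;\Pi_k\mid\Phi_k)$, so that $I_p=0$.

The omitted labels lie in no discarded instance. Hence $\Phi_k$ determines the input of every party other than $k$. For $k\ge1$, party $k$ is silent between $\Pi_k$ and $\Pi_{k-1}$, and so
$$I_k=I(P_k;\Pi_{k-1}\mid\Phi_k).\tag{3}$$

Similarly, $(\Pi_0,\Phi_0)$ determines the output. With probability at least $1/2$, the output names at least $\epsilon n$ active edges, all of them present. If $P_0$ were independent of $\Pi_0$ given $\Phi_0$, this probability would be at most $2^{-\epsilon n}$. Data processing for relative entropy gives
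$$I_0\ge\epsilon n/2-1\ge\epsilon n/4.$$

Now fix $k\ge1$. Let $Y$ be the labels of all children of active instances of level $k$, and write $\Phi_k=(G,Y)$. Then $\Phi_{k-1}=(G,P_k,Q,Y_{\rm Di})$, where $Q$ consists of the labels of the noise children of active instances of level $k+1$.

Given $(G,P_k,Y_{\rm Di})$, the variable $Q$ and the rest of $Y$ are independent. The former affects only party $k$, and the latter only party $k-1$. By the rectangle property they remain independent given $\Pi_{k-1}$. Writing $\beta$ for the entropy of a label of level $k-1$, we obtain
$$I_{k-1}=\beta\,\mathbb E|\mathrm{Sp}|-H(Y_{\rm Sp}\mid Y_{\rm Di},P_k,G,\Pi_{k-1}).$$

Apply Lemma 6 to $(Y,P_k)$ conditioned on each value of $(G,\Pi_{k-1})$. Given $G$ alone, $Y$ and $P_k$ are independent and uniform. So the average of $\Delta$ is $I(Y;\Pi_{k-1}\mid G,P_k)\le p(p+1)S$, and the average of $\kappa$ is $I_k$ by (3). Using $\nu\le\nu_k$ and Jensen's inequality,
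$$I_{k-1}\le O\Big(\frac S{\epsilon^2q_k}\Big)+I_k+O\Big(\nu_{k-1}\beta\Big(\frac{I_k}{\epsilon\nu_{k-1}}\Big)^{1/4}\Big).$$
We have $q_k\nu_{k-2}=tn$ and $\nu_{k-1}\beta=O(\nu_{k-2}\log n)$. Therefore $\delta_k=I_k/\nu_{k-1}$ satisfies
$$\delta_{k-1}\le O\Big(\frac S{\epsilon^2tn}\Big)+\delta_k+O\big((\delta_k/\epsilon)^{1/4}\log n\big).$$
Since $\delta_p=0$ and $\delta_0\ge\epsilon/4$, iterating $p$ times gives $S\ge tn\,(\epsilon/\log n)^{O_p(1)}$. ∎

## 6 Upper Bound

Let $L$ be a large constant multiple of $\lceil\log n\rceil$. Let $\alpha$ and $w$ be powers of two with $2\le\alpha\le n$ and $L\le w\le 2n$. Define
$$D_{-1}=1,\qquad D_0=\alpha,\qquad D_k=\alpha wD_{k-1}D_{k-2}=\alpha^{F_{k+3}-1}w^{g_k}.$$
Assuming $D_p\ge n/\alpha$, we compute an $O(\alpha)$-approximation in space $\tilde O(nw)$. We may take the least such $p\ge1$, so that $D_k\le n$ for $k<p$.

The algorithm returns a maximum matching among the edges found by its samplers. Wrong guesses therefore do no harm, and a constant success probability can be amplified by parallel repetition. One sampled edge suffices if $\mu<100\alpha$, so assume otherwise. We try all powers of two $B\le n/\alpha$ and analyze the one with $\mu/(2\alpha)<B\le\mu/\alpha$.

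The first pass estimates all degrees and declares some vertices *low*. It does this so that low vertices have degree at most $B$ and all others have degree at least $B/4$.

*The Peeling Process.* Let $\mathcal D_1=\{D_1/\alpha\}=\{\alpha w\}$. For $2\le k\le p$, let $\mathcal D_k$ be the set of powers of two in $[D_{k-1},D_k/\alpha]$. The elements of these sets are the *steps*. Consecutive steps differ by a factor of at most $\alpha$. For each step $d$, let $U_d$ contain each vertex independently with probability $L/d$.

> **Algorithm 1.** Initially the low vertices are alive. For each step $d$, in decreasing order:
> 1. Let $R_d$ be the set of living vertices.
> 2. Every vertex of $R_d\cap U_d$ sends a signal to its neighbors.
> 3. Every vertex of $R_d$ that has received at least $L$ signals in total dies.

The *load* of $v$ starts at $0$ and grows by $|N(v)\cap R_d|/d$ in each step $d$ with $v\in R_d$. Here $N(v)$ is the neighborhood of $v$. Let $\lambda(v)$ be the final load.

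**Lemma 7.** *With high probability, the following hold for all $v$ and $d$.*

1. *If $v$ survives step $d$, then $|N(v)\cap R_d|\le2d$.*
2. *If $v\in R_d$, then $|N(v)\cap R_d|\le2\alpha d$.*
3. *$\lambda(v)\le3\alpha$, and $\lambda(v)\ge1/2$ if $v$ dies.*

*Proof.* The signal count of a living vertex is a sum of indicators whose conditional expectations add up to $L$ times its load. Apply the Chernoff bound for adapted indicators. With high probability, a vertex with fewer than $L$ signals has load at most $2$, and a vertex that dies has load at least $1/2$.

This gives item 1. Item 2 follows from item 1 for the preceding step, or from $B\le D_p$ in the first step. Finally, the last step in which $v$ is alive adds at most $2\alpha$ to a load of at most $2$. ∎

*Implementation of Algorithm 1 as a Dynamic Streaming Algorithm.* Let $X$ be a further independent vertex sample of rate $1/\alpha$. Define the nested sets
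$$A_k=\bigcup_{d\ge D_k}U_d\quad(k\ge1),\qquad A_0=A_1\cup X,\qquad A_{-1}=\text{all vertices}.$$
The set $A_k$ contains each vertex independently with probability at most $2L/D_k$.

**Lemma 8.** *Fix a constant $c_0\le0.01$. There is a one-pass procedure with space $\tilde O(nw)$ for which, on every graph, one of the following holds.*

*(i) With constant probability it finds a matching of size $\Omega(B)$.*

*(ii) Fewer than $B$ vertices are not low, and with probability $1-10c_0-o(1)$ it finds all edges between the low vertices of $A_{p-1}$ and the low vertices of $A_{p-2}$.*

*Proof.* Let $\theta$ be the probability that a vertex sample of rate $1/B$ spans an edge. The procedure runs two routines in parallel.

The first routine assigns the vertices to $B$ random buckets and samples an edge inside each bucket. If $\theta\ge c_0$, then with probability at least $c_0/2$ it obtains at least $c_0B/2$ disjoint edges. This is (i).

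Now let $\theta<c_0$. Suppose that $B$ vertices had degree at least $B/4$, and take two independent samples of rate $1/(2B)$. With probability at least $(1-e^{-1/2})(1-e^{-1/8})>0.01$, the first contains such a vertex and the second contains one of its neighbors. This contradicts $\theta<c_0$, so fewer than $B$ vertices are not low.

Let $a,a'$ be the rates of $A_{p-1},A_{p-2}$. The second routine assigns the vertices of these two sets independently at random to $\lceil20(aB+L)\rceil$ and $\lceil20(a'B+L)\rceil$ parts respectively. It runs one sampler between each part of the first set and each part of the second. It repeats this $O(\log n)$ times. Since $B\le n/\alpha\le D_p$, its space is
$$\tilde O\Big(\frac{B^2}{D_{p-1}D_{p-2}}+n\Big)=\tilde O\Big(\frac{B^2\alpha w}{D_p}+n\Big)=\tilde O(nw).$$

The union of a fixed pair of parts is a vertex sample of rate at most $1/B$. By Markov's inequality, with probability at least $1-10c_0$ the sets $A_{p-1},A_{p-2}$ are such that this union spans an edge with conditional probability at most $0.1$. With high probability, every low vertex also has at most $2(aB+L)$ neighbors in $A_{p-1}$ and at most $2(a'B+L)$ in $A_{p-2}$. Fix sets with these properties.

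Consider an edge between low vertices $u\in A_{p-1}$ and $v\in A_{p-2}$. The other vertices of their two parts span an edge with probability at most $0.1$. They include a neighbor of $u$ or $v$ with probability at most $0.4$. If neither happens, the sampler for these parts returns $uv$. The repetitions therefore find every such edge with high probability. ∎

From now on assume case (ii). The low vertices then span a matching of size at least $\mu-B\ge\mu/2$.

If $p=1$, then with constant probability $\Omega(\mu/\alpha)$ edges of this matching meet $X$. Lemma 8 finds them, and we are done. So let $p\ge2$, and number the passes $k=p,\dots,1$.

**Lemma 9.** *In space $\tilde O(nw)$ one can ensure the following. After pass $k\ge2$, we know for each vertex of $A_{k-2}$ whether and when it dies during the steps $d\ge D_{k-1}$.*

*Proof.* For $k=p$, all senders in these steps lie in $A_{p-1}\subseteq A_{p-2}$. The edges found by Lemma 8 suffice to simulate the steps.

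Let $k<p$, and let $d^*=D_k/\alpha$ be the first step of $\mathcal D_k$. By induction we know the fate of each vertex of $A_{k-1}$ before step $d^*$. In particular, we know the senders $R_d\cap U_d$ for all $d\ge d^*$, and we know the set
$$H=R_{d^*}\cap\bigcup_{d\in\mathcal D_k}U_d.$$
For each $v\in A_{k-2}$, we collect $L$ edges from $v$ to each of these sender sets, and $8LwD_{k-2}$ edges from $v$ to $H$. Since $|A_{k-2}|=\tilde O(n/D_{k-2})$ with high probability, this takes space $\tilde O(nw)$.

The edges to the sender sets determine the fate of $v$ through step $d^*$. A survivor has at most $2d^*$ neighbors in $R_{d^*}$. The sample $\bigcup_{d\in\mathcal D_k}U_d$ has rate at most $2L/D_{k-1}$ and is independent of $R_{d^*}$. So with high probability, every vertex with at most $2d^*$ neighbors in $R_{d^*}$ has at most $8Ld^*/D_{k-1}=8LwD_{k-2}$ neighbors in $H$.

We thus know all edges from the survivors in $A_{k-2}$ to $H$. The set $H\subseteq A_{k-2}$ contains every sender in the remaining steps of $\mathcal D_k$, so we can simulate those steps. ∎

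Before the last pass we therefore know $X\cap R_d$ for every step $d$. In the last pass, for every vertex $v$, we collect $4w$ edges from $v$ to $X\cap R_{\alpha w}$. For every $v$ and $d$, we also sample one edge from $v$ to $X\cap R_d$.

**Lemma 10.** *With probability bounded below by an absolute positive constant, these edges contain a matching of size $\Omega(\mu/\alpha)$.*

*Proof.* Fix a run of Algorithm 1 that satisfies Lemma 7. The sample $X$ is independent of this run.

If fewer than $\mu/4$ vertices die, the survivors span a matching of size at least $\mu/4$. With constant probability, $\Omega(\mu/\alpha)$ of its edges meet $X$. Each survivor has at most $2\alpha w$ neighbors in $R_{\alpha w}$, and with high probability at most $4w$ of them lie in $X$. So all these matching edges are collected.

Suppose now that at least $\mu/4$ vertices die. An *arc* is a triple $(a,v,d)$ such that $a,v\in R_d$ are adjacent and $a$ eventually dies. Its *tail* is $a$ and its *head* is $v$. With high probability, each $v\in R_d$ has at most $4d$ neighbors in $X\cap R_d$. If $a\in X$, the sampler for $(v,d)$ then returns $av$ with probability at least $1/(4d)$.

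Let $c=1/14$. For the analysis, we discard samples at random so that an arc with $a\in X$ is retained, or *marked*, with probability exactly
$$\frac c{d\,\lambda(a)}\le\frac1{7d}.$$
For the negligible set of exceptional $X$, define the marks independently with these same probabilities. Given $X$, any two marks are then independent or mutually exclusive.

Let $T$ be the number of marked arcs. Each dead vertex contributes $c/\alpha$ to $\tau=\mathbb ET$, so $\tau\ge c\mu/(4\alpha)\ge1$. Given that $(a,v,d)$ is marked, the expected number of other marked arcs is

- at most $c$ among arcs with tail $a$;
- at most $2c\lambda(v)/\alpha\le6c$ among arcs with head $v$ and another tail;
- at most $\tau$ among all arcs with another tail.

Let $T'$ count the marked arcs that share neither their tail as a tail nor their head as a head with another marked arc. Then $\mathbb ET'\ge\tau/2$, and
$$\mathbb E[T'^2]\le\mathbb E[T^2]\le\tau(1+c+\tau)\le3\tau^2.$$
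By the Paley–Zygmund inequality, $T'\ge\tau/4$ with probability at least $1/48$. These arcs form vertex-disjoint directed paths and cycles, so they contain a matching of size at least $T'/3$. ∎

We choose $c_0$ so small that the failure probability $10c_0$ in Lemma 8 is less than half of the success probabilities above. The whole algorithm then succeeds with constant probability.

**Theorem 3.** *There is a constant $\alpha_0$ such that, for all $p\ge1$ and $\alpha_0\le\alpha\le n^{1/F_{p+3}}$, an $\alpha$-approximate maximum matching of a general graph can be found with high probability in $p$ passes over a turnstile stream, using $\tilde O(S_p(n,\alpha))$ bits.*

*Proof.* Run $O(\log n)$ copies of the algorithm with a power of two $\alpha'=\Theta(\alpha)$, small enough that the resulting ratio is at most $\alpha$. Take for $w$ the least power of two that is at least both $L$ and $(n/\alpha'^{F_{p+3}})^{1/g_p}$. Then $D_p\ge n/\alpha'$. Since $F_{p+3}\le3g_p$, we have $nw=\tilde O(S_p(n,\alpha))$. ∎

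**Corollary 1.** *Let $\varphi$ be the golden ratio. For every constant $\alpha\ge\alpha_0$, the number of passes needed for an $\alpha$-approximation in space $\tilde O(n)$, on turnstile streams of length $n^{O(\log\log n)}$, is*
$$\log_\varphi\frac{\log n}{\log\log n}\pm O(1).$$

*Proof.* By Theorems 1 and 3, the threshold is at $g_p=\Theta(\log n/\log\log n)$, and $g_p=\Theta(\varphi^p)$. ∎

## References

- [ABKNS25] S. Assadi, S. Behnezhad, C. Konrad, K. K. Naidu, J. Sundaresan. Settling the pass complexity of approximate matchings in dynamic graph streams. SODA 2025; arXiv:2407.21005.
- [ACGMW15] K. J. Ahn, G. Cormode, S. Guha, A. McGregor, A. Wirth. Correlation clustering in data streams. ICML 2015.
- [AGM12] K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
- [AHLW16] Y. Ai, W. Hu, Y. Li, D. P. Woodruff. New characterizations in turnstile streams with applications. CCC 2016.
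- [AJX26] S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656.
- [AKLY16] S. Assadi, S. Khanna, Y. Li, G. Yaroslavtsev. Maximum matchings in dynamic graph streams and the simultaneous communication model. SODA 2016.
- [AKNS24] S. Assadi, C. Konrad, K. K. Naidu, J. Sundaresan. $O(\log\log n)$ passes is optimal for semi-streaming maximal independent set. STOC 2024.
- [AS22] S. Assadi, V. Shah. An asymptotically optimal algorithm for maximum matching in dynamic streams. ITCS 2022.
- [C+16] R. Chitnis et al. Kernelization via sampling with applications to finding matchings and related problems in dynamic graph streams. SODA 2016.
- [C+18] A. Czumaj et al. Round compression for parallel matching algorithms. STOC 2018.
- [DK20] J. Dark, C. Konrad. Optimal lower bounds for matching and vertex cover in dynamic graph streams. CCC 2020.
- [HLY19] K. Hosseini, S. Lovett, G. Yaroslavtsev. Optimality of linear sketching under modular updates. CCC 2019.
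- [JLY26] C. Jiang, Y. Liu, H. Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. Preprint, 2026.
- [JST11] H. Jowhari, M. Sağlam, G. Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. PODS 2011.
- [KMNT20] M. Kapralov, S. Mitrović, A. Norouzi-Fard, J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020.
- [KNW10] D. M. Kane, J. Nelson, D. P. Woodruff. An optimal algorithm for the distinct elements problem. PODS 2010.
- [Kon15] C. Konrad. Maximum matching in turnstile streams. ESA 2015; arXiv:1505.01460.
- [KP20] J. Kallaugher, E. Price. Separations and equivalences between turnstile streaming and linear sketching. STOC 2020.
- [KV83] V. A. Kaimanovich, A. M. Vershik. Random walks on discrete groups: boundary and entropy. Ann. Probab., 1983.
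- [LMSV11] S. Lattanzi, B. Moseley, S. Suri, S. Vassilvitskii. Filtering: a method for solving graph problems in MapReduce. SPAA 2011.
- [LNW14] Y. Li, H. L. Nguyen, D. P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. STOC 2014.
- [Min73] J. Mineka. A criterion for tail events for sums of independent random variables. Z. Wahrsch. Verw. Gebiete, 1973.
- [Win16] A. Winter. Tight uniform continuity bounds for quantum entropies. Comm. Math. Phys., 2016.

## A Missing Proofs

### A.1 Proof of Lemma 3

We combine an entropy argument for random walks (compare [KV83]) with the extraction of Bernoulli parts (compare [Min73]). Entropies in this proof use natural logarithms.

*Construction of $V$.* Choose one summand $X_i$ uniformly at random, and split the others at random into $K$ blocks of size $\ell$, with sums $U_1,\dots,U_K$. For any $\ell+1$ of the summands, with sum $\Sigma$, independence gives
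$$\sum_jI(X_j;\Sigma)\le H(\Sigma)\le m\ln((\ell+1)R)\le\ell/32.$$
By symmetry, we can fix $i$ and the blocks so that the average over $b$ of $I(X_i;X_i+U_b)$ is at most $1/32$.

This mutual information is the mean, over values $a$ of $X_i$, of the relative entropy of $U_b+a$ from $U_b+X_i$. By Markov's and Pinsker's inequalities, at least half of the values $a$ satisfy
$$\frac1K\sum_b\mathrm{TV}(U_b+a,U_b+X_i)\le\frac14.$$
Let $A$ be the set of these values, and let $V=A-A$. Then $|A|\ge2^{-\sigma-1}R^m$, and
$$\frac1K\sum_b\mathrm{TV}(U_b,U_b+v)\le\frac12\qquad\text{for all }v\in V.\tag{4}$$

*Property (a).* Translate $A$ by each of the $2^r$ subset sums of the given vectors. All translates lie in a box with $(R+2r\Lambda)^m\le2R^m$ points. Since $r>\sigma+2$, two of them intersect. The difference of the corresponding subset sums lies in $V$.

*Property (b).* Fix $v\in V$. Let $\phi_b$ be the probability mass function of $U_b$, and put $\psi_b(u)=\min\{\phi_b(u),\phi_b(u+v)\}$. The total mass of $\psi_b$ is $\lambda_b=1-\mathrm{TV}(U_b,U_b+v)$, and
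$$\phi_b(u)\ge\tfrac12\big(\psi_b(u)+\psi_b(u-v)\big).$$
So with probability $\lambda_b$, the vector $U_b$ can be generated as a random vector plus $v$ times an independent fair bit.

Do this independently for all blocks. Then $U=U'+\xi v$, where, given $U'$ and the number $K'$ of blocks generated in this way, $\xi$ has law $\mathrm{Bin}(K',1/2)$. By (4), $K'\ge K/4$ except with probability $e^{-\Omega(K)}$.

Let $\epsilon=1/(Mn)$, so that $\epsilon^2K=n^6$. For $0\le j\le(1+\epsilon/3)K'/2$,
$$\frac{\Pr[\xi+1=j]}{\Pr[\xi=j]}=\frac j{K'-j+1}\le e^\epsilon.$$
When $K'\ge K/4$, larger values of $\xi+1$ have total probability $e^{-\Omega(\epsilon^2K)}$. Hence, for every $f$ with values in $[0,1]$,
$$\mathbb Ef(U+v)\le e^\epsilon\,\mathbb Ef(U)+e^{-\Omega(n^6)}.$$
Applying this $M$ times to translates of $f$ gives $\mathbb Ef(U+v)\le e^{1/n}\mathbb Ef(U)+e^{-n^5}$ for all $v\in MV$. Since $V=-V$, the same inequality holds with $U$ and $U+v$ exchanged. Together they give (b). ∎

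### A.2 Proof of Lemma 6

We use the following continuity bound [Win16, Lemma 2]. If two joint laws are at total variation distance $\theta$, then the conditional entropies of a $2^\beta$-valued variable under them differ by at most
$$2\theta\beta+(1+\theta)H_2\big(\tfrac\theta{1+\theta}\big)=O(\beta\sqrt\theta),$$
where $H_2$ is the binary entropy function.

Let $T$ be a sub-tuple of the coordinates of $P$, and let $W$ be a set of cells determined by $T$. Write $Y_{-W}$ for the symbols outside $W$, and define
$$\rho(W\mid T)=\beta\,\mathbb E|W|-H(Y_W\mid Y_{-W},T).$$
This quantity is nondecreasing in $T$, and nondecreasing and submodular in $W$. For the set of all cells and $T=P$, it equals $\Delta$. If $\mathrm{No}$ is the set of noise cells, the left side of the lemma is $\rho(\mathrm{No}\cup\mathrm{Sp}\mid P)-\rho(\mathrm{No}\mid P)$.

*Adding cells one at a time.* Fix $(i,j)\in[h]^2$; we will average over this choice. Let $T_0$ consist of the first $i-1$ listed rows and the first $j-1$ listed columns of every grid. Let $W_0\subseteq\mathrm{No}$ be the union of these lines. Let $z_{iju}$ be the cell $(a_i,b_j)$ of grid $u$.

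Start from $(W,T)=(W_0,T_0)$. For $u=1,\dots,\nu$, add the cells $c_1,\dots,c_q$ of grid $u$, and then $z_{iju}$, to both $W$ and $T$. Call the final set $W^*$. By submodularity and monotonicity, the left side of the lemma is at most $\rho(W^*\mid P)-\rho(W_0\mid T_0)$.

Adding a cell $c$ increases $\rho(W\mid T)$ by at most $I(Y;c\mid T)+d(c)$, where
$$d(c)=\rho(W\cup\{c\}\mid T,c)-\rho(W\mid T,c).$$
Replacing the final $T$ by $P$ adds at most $I(Y;P\mid T)$. By the chain rule, all these mutual informations sum to at most $I(Y;P)\le\kappa$. It remains to bound the sum of the terms $d(c)$.

*Comparison with $z_{iju}$.* Suppose that $c$ belongs to grid $u$. We compare $d(c)$ with $d(z_{iju})$, both evaluated at the current $(W,T)$. We have
$$d(c)=\beta-H(Y_c^*\mid Y_{-(W\cup\{c\})},T,c),$$
where $Y_c^*$ is $Y_c$ if $c\notin W$ and a fresh uniform symbol otherwise.

Put $\zeta(c)=2\log q-H(c\mid Y,T)$. By Pinsker's inequality, the law of $(Y,T,c)$ is within distance $\sqrt{\zeta(c)}$ of the law in which $c$ is an independent uniform cell of grid $u$. The same holds for $z_{iju}$. The continuity bound gives
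$$d(c)\le d(z_{iju})+O\big(\beta\,(\zeta(c)+\zeta(z_{iju}))^{1/4}\big).\tag{5}$$

*The first term of (5).* Order all cells $z_{i'j'u'}$ lexicographically by $(i',j',u')$. The current $W$ contains the set $W_<$ of predecessors of $z_{iju}$. Conditioning on all of $P$ and using submodularity,
$$d(z_{iju})\le\rho(W_<\cup\{z_{iju}\}\mid P)-\rho(W_<\mid P).$$
Summed over all $(i,j,u)$, the right sides telescope to at most $\Delta$. Each grid contributes $q+1$ added cells. So after averaging over $(i,j)$, the first terms total at most $(q+1)\Delta/h^2\le2q\Delta/h^2$.

*The second term of (5).* Reveal the coordinates of $P$ in any order, given $Y$. The *deficit* of a coordinate is the logarithm of its range size minus its conditional entropy. Deficits are nonnegative, sum to $\kappa$, and can only decrease if we condition on less.

Revealing all rows and columns first shows that the values $\zeta(c)$ of the $\nu q$ listed cells sum to at most $\kappa$.

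Revealing the listed rows last, in lexicographic order of $(i,u)$, shows that the row coordinate of $z_{iju}$ contributes at most $\kappa/(\nu h)$ on average to $\zeta(z_{iju})$. The same holds for the column coordinate.

Thus $\zeta(c)+\zeta(z_{iju})$ has average $O(\kappa/(\nu h))$ over $(i,j)$ and the $\nu(q+1)$ added cells. By Jensen's inequality, the second terms total $O\big(\nu q\beta(\kappa/(\nu h))^{1/4}\big)$ on average over $(i,j)$. Adding the three contributions proves the lemma. ∎
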